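# Collision of two kinks with long-range tails at low speed

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe for all time the symmetric collision of two slow kinks in the $\phi^8,\phi^{10},\dots$ models, and in a class of smooth potentials containing them. The vacuum between the kinks is massless. The tails therefore decay only like a power, and the linearized operator around a kink has no spectral gap. We prove that the collision is nevertheless elastic up to an exponentially small error. If the incoming speed $\nu$ is small, the kinks leave with speed $\nu+O(e^{-c/\nu})$, and the remainder has size $O(e^{-c/\nu})$ in the energy space. This holds for every odd solution that converges to two free kinks as $t\to-\infty$, with no assumption on the rate. We also prove that such solutions exist.

## 1. Introduction

We study the scalar field equation

$$\phi_{tt}-\phi_{xx}+U'(\phi)=0,\qquad U=\tfrac12W^2,\qquad W(\phi)=\phi^n(1-\phi^2)W_0(\phi^2).\tag{1.1}$$

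Here $n\ge2$ is an integer, and $W_0$ is a smooth positive function with $W_0(0)=1$. The choice $W_0\equiv1$ gives the $\phi^{2n+4}$ model. The excluded value $n=1$ corresponds to the $\phi^6$ model.

The kink $H$ solves $H'=W(H)$ and joins $0$ to $1$. It approaches $1$ exponentially, whereas

$$H(x)\sim\big((n-1)|x|\big)^{-1/(n-1)}\qquad\text{as }x\to-\infty .$$

We consider odd solutions going from $-1$ to $1$. They contain two kinks whose long tails face each other. We restrict them to $x>0$ and work in

$$\mathfrak X=\{(\phi,\dot\phi):\ \phi(0)=0,\ \phi-1\in H^1(0,\infty),\ \dot\phi\in L^2(0,\infty)\}.$$

It is standard that (1.1) is globally well posed in $\mathfrak X$ and propagates $H^2\times H^1$ regularity of odd data. The densities

$$T_{00}=\tfrac12\phi_t^2+\tfrac12\phi_x^2+U,\qquad T_{01}=-\phi_t\phi_x,\qquad T_{11}=T_{00}-2U$$

satisfy $\partial_tT_{00}+\partial_xT_{01}=0$ and $\partial_tT_{01}+\partial_xT_{11}=0$. We set

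$$E=\int_0^\infty T_{00}\,dx,\qquad P=\int_0^\infty T_{01}\,dx,\qquad M=\int_0^1W(s)\,ds .$$

The energy $E$ is conserved. We also use the constants

$$\kappa=\frac{n+1}{n-1},\qquad c_n=\int_0^\infty\frac{ds}{\sqrt{1+s^{2n}}}.$$

To locate the kink, fix a smooth function $m$ that equals $1$ on $(-\infty,\frac14]$, equals $0$ on $[\frac34,\infty)$, and is strictly decreasing in between. Define

$$a[\phi]=\int_0^\infty m(\phi)\,dx,\qquad a(t)=a[\phi(t)].$$

We translate $H$ so that $\int_{\mathbb R}(m(H)-\mathbf 1_{x<0})\,dx=0$. With $\gamma_w=(1-w^2)^{-1/2}$, the kink with velocity $w$ and centre $z$ is

$$\vec H_{w,z}=\big(H(\gamma_w(x-z)),\,-w\gamma_wH'(\gamma_w(x-z))\big).$$

The energy distance to it is given by $\mathbf d(t;w,z)^2=\mathcal N_z\big((\phi,\phi_t)(t)-\vec H_{w,z}\big)$, where

$$\mathcal N_z(f,g)=\int_0^\infty\big(g^2+f_x^2+\rho_z^2f^2+f^{2n}\big)dx,\qquad \rho_z(x)=\frac1{1+(z-x)_+}.$$

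Our main results are the following.

**Theorem 1.1.** *There are $c,C,\nu_0>0$ with the following property. Let $0<\nu<\nu_0$, and let $\phi$ be any solution in $\mathfrak X$ such that*

$$\lim_{t\to-\infty}\mathbf d(t;-\nu,-\nu t)=0.\tag{1.2}$$

*Then there is a time $t_1$ such that*

$$\mathbf d(t;\nu,a(t))+|\dot a(t)-\nu|\le e^{-c/\nu}\qquad\text{for all }t\ge t_1.\tag{1.3}$$

*Moreover, $w(t)=P/\sqrt{M^2+P^2}$ is nondecreasing, with $w(-\infty)=-\nu$ and $\nu-e^{-c/\nu}\le w(+\infty)\le\nu$. For all $t\in\mathbb R$,*

$$\mathbf d(t;w(t),a(t))+|\dot a(t)-w(t)|\le Ca(t)^{-\kappa/2}+e^{-c/\nu}.\tag{1.4}$$

*Finally, as $\nu\to0$,*

$$\min_t a(t)=(1+o(1))\Big(\frac{c_n^{\kappa+1}}{\kappa M\nu^2}\Big)^{1/\kappa}.\tag{1.5}$$

**Theorem 1.2.** *For $0<\nu<\nu_0$ there is a solution satisfying (1.2). Every such solution satisfies, as $t\to-\infty$, $a(t)+\nu t\to0$ and $\mathbf d(t;-\nu,a(t))^2=O(|t|^{-\kappa'})$ for all $\kappa'<\kappa$.*

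**Remark 1.3.** The bound is exponential although $U$ need not be analytic. The term $a^{-\kappa/2}$ in (1.4) is the size of the overlap of the two tails. The distance (1.5) is the one given by the force that Manton predicted in [8].

**Remark 1.4.** We do not prove that the solution in (1.2) is unique or that its defect is nonzero. We also do not treat solutions that are not odd.

Kinks with power-law tails have been studied extensively in physics. Their interaction is not obtained correctly by adding two profiles [3]. Manton [8] and Christov et al. [4] computed it formally from an accelerating kink, neglecting radiation. Numerical studies of collisions include [2, 4]. Since the field between the kinks is massless, it is not evident that radiation can be neglected.

As far as we know, the published rigorous results on interacting kinks all assume $U''>0$ at the vacua. Under this hypothesis, Chen and Jendrej [5] constructed multi-kinks, and Jendrej, Kowalczyk and Lawrie [6] classified strongly interacting kink–antikink pairs. The closest work is Moutinho's. He proved that slow collisions are elastic up to $O(\nu^k)$, for every $k$, for two kinks of the $\phi^6$ model [10] and for two opposite solitons of nonlinear Schrödinger equations [11]. Both proofs use exponential tails and a spectral gap. Theorem 1.1 requires neither between the kinks, and it replaces $O(\nu^k)$ by an exponential bound. For comparison, nearly equal solitons of the quartic gKdV equation collide with a defect of polynomial size [9].

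**Notation.** Constants in $\lesssim$, $\simeq$ and $O(\cdot)$, and the constant $c>0$, depend only on $W$ and $m$ unless stated otherwise. They may change from line to line. The symbol $o(1)$ refers to $\nu\to0$, uniformly in all other variables, and $\nu$ is always small. Integrals in $x$ without limits are over $(0,\infty)$. Differential identities are computed for regular solutions and extend by density, in integrated form.

### 1.1. Outline of the proof

We follow the three steps of [11]:

1. Construct an approximate solution of very high order.
2. Estimate the remainder by an energy corrected with a momentum term.
3. Control the remaining infinite time by the monotonicity of the momentum of an odd solution on a half-line.

The first two steps need new arguments.

When the kinks are at $\pm a$, the lowest frequency between them is of order $1/a$, while the configuration changes at the rate $\nu/a$. The ratio is $\nu$ at every separation. In Section 3 we exploit this after a hodograph transformation, which makes the value of the field the independent variable. The equation is then analytic in the unknown, and we can improve the approximation about $1/\nu$ times. This optimal truncation is Neishtadt's idea [12]. The first approximation is essentially Manton's accelerating kink.

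The approach phase is infinitely long, and the kinks compress any radiation trapped between them. A Gronwall estimate with an unspecified exponent would therefore be useless. In Section 4 we weight the momentum correction with the velocity of the level sets of the approximate solution. This shows that the energy of the remainder grows at most like $a^{-n/(n-1)-o(1)}$ as $a$ decreases. The errors we commit are of size $a^{-\kappa}$, and the inequality $\kappa>n/(n-1)$ closes the argument.

Section 5 contains the third step, and Section 6 proves Theorem 1.1. Theorem 1.2 is proved in the Appendix.

## 2. Background

We begin with the Bogomolny identity [1] for a moving kink. Put

$$D_w[\phi,\dot\phi]=\frac12\int\Big((\dot\phi+w\phi_x)^2+\big(\gamma_w^{-1}\phi_x-W(\phi)\big)^2\Big)dx .$$

Along a solution we write $D_w(t)$.

**Lemma 2.1.** *On $\mathfrak X$ we have*

$$D_w=E-wP-M/\gamma_w.\tag{2.1}$$

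*If $|w|\le\frac12$ and $D_w\le1$, then $|E-M\gamma_w|+|P-Mw\gamma_w|\lesssim D_w^{1/2}$.*

*Proof.* Expand the squares and use $\int W(\phi)\phi_x\,dx=M$. As a function of $w$, (2.1) is nonnegative and has bounded second derivative on $[-\frac34,\frac34]$. Hence its first derivative $Mw\gamma_w-P$ is $O(D_w^{1/2})$. The bound for $E$ then follows from (2.1). ∎

We call a state or a solution *slow* if $E\le M+O(\nu^2)$.

**Lemma 2.2.** *For a slow state, $1/a[\phi]=o(1)$ and $\|\phi-H(\cdot-a[\phi])\|_{L^\infty}=o(1)$. For a slow solution, $a(t)$ is $C^1$ and*

$$|\dot a-w|\lesssim D_w^{1/2}.\tag{2.2}$$

*Proof.* The function $\Gamma(x)=\int_0^{\phi(x)}|W|$ goes from $0$ to $M$, and its total variation is at most $E$. Thus $\Gamma(x)\le\Gamma(x')+O(\nu^2)$ whenever $0\le x\le x'\le\infty$. In particular $\phi$ is bounded.

Choose $x_0$ with $\phi(x_0)=H(0)$. By (2.1) with $w=0$, we have $\|\phi_x-W(\phi)\|_{L^2}=O(\nu)$. Gronwall's lemma gives $\phi-H(\cdot-x_0)=o(1)$ on $\{x\geq 0:|x-x_0|\le L\}$, for each fixed $L$. Since $\phi(0)=0$, this forces $x_0>L$. The almost monotonicity of $\Gamma$ extends the estimate to the half-line, and then $a[\phi]=x_0+o(1)$.

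Finally,

$$\dot a=\int m'(\phi)\phi_t\,dx=w+\int m'(\phi)(\phi_t+w\phi_x)\,dx,$$

and $m'(\phi)$ is supported in $|x-a|\lesssim1$. ∎

Let $(\phi,\dot\phi)$ be slow, and put $a=a[\phi]$ and $\rho=\rho_a$. A *background* is a pair $(\Phi,\Pi)$ with $(1-\Phi,\Pi)\in H^1\times L^2$ and

$$0\le\Phi<1,\qquad \Phi_x\ge W(\Phi),\qquad a[\Phi]=a,\qquad\|\Phi-H(\cdot-a)\|_{L^\infty}=o(1).$$

An example is $\vec H_{w,a}$ with $|w|\le2\nu$. Integrating $\Phi_x\ge W(\Phi)$ gives $\Phi^{n-1}\lesssim\rho$. Therefore

$$|W'(\Phi)|\lesssim\rho,\qquad|U''(\Phi)|\lesssim\rho^2,\qquad|U'(\Phi)|\lesssim\rho\,\Phi_x.\tag{2.3}$$

Write $f=\phi-\Phi$, $g=\dot\phi-\Pi$ and $R=U(\Phi+f)-U(\Phi)-U'(\Phi)f$. For a function $b(x)=O(\nu)$, define

$$\mathcal E_b=\int\Big(\tfrac12g^2+\tfrac12f_x^2+R+b\,gf_x\Big)dx .$$

**Lemma 2.3 (Coercivity).** *We have $\mathcal E_b\simeq\mathcal N_a(f,g)$. There is a constant $K$ such that $R\ge0$ on $[0,a-K]$ and*

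$$\int_0^{a-K}\big(\tfrac12g^2+\tfrac12f_x^2+R\big)dx\le(1+O(\nu))\,\mathcal E_b.\tag{2.4}$$

*Proof.* Use the variable $y=x-a$. The function $m(\phi)-m(\Phi)$ has zero integral and is supported in a fixed interval $|y|\le K_0$. Since $m$ is monotone, and strictly so near $\frac12$, the function $f$ vanishes at some $y_0\in[-K_0,K_0]$.

Let $K>K_0$ and $B=\partial_y-W'(H)$. Then

$$\int_{-K}^\infty\big(f_y^2+U''(H)f^2\big)dy=\|Bf\|_{L^2(-K,\infty)}^2-W'(H(-K))f(-K)^2,$$

$$f(y)=H'(y)\int_{y_0}^y\frac{Bf}{H'}.$$

By the Cauchy–Schwarz inequality, the boundary term is at most $\|Bf\|^2$ times

$$W'(H(-K))\,W(H(-K))^2\int_{H(-K)}^{H(K_0)}\frac{ds}{W(s)^3}.$$

This factor tends to $\frac n{3n-1}<\frac12$ as $K\to\infty$. Fix $K$ so large that it is below $\frac12$, and that $U''(s)\simeq s^{2n-2}$ for $|s|\le2H(-K)$.

On $(-K,\infty)$ the kernel in the formula for $f$ is $O(e^{-c|y-y'|})$. Hence $\|f\|_{H^1(-K,\infty)}\lesssim\|Bf\|$. Since $R=\frac12U''(H)f^2+o(1)f^2$, we obtain

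$$\int_{y>-K}\big(\tfrac12f_x^2+R\big)dx\simeq\|f\|^2_{H^1(-K,\infty)}.$$

For $y<-K$, Taylor's formula gives $R\simeq\Phi^{2n-2}f^2+f^{2n}$. Hardy's inequality with base point $y_0$ bounds $\int_{y<y_0}\rho^2f^2$ by $C\int f_x^2$. Finally, $\int b\,gf_x=O(\nu)\mathcal N_a$. Both claims follow. ∎

The lemma does not require $f$ to be smaller than the tail of $\Phi$.

**Lemma 2.4.** *Let $|w|\le2\nu$ and $\Delta=D_w[\Phi,\Pi]+\Phi(0)^{n+1}$. Then*

$$\mathcal N_a(f,g)\lesssim D_w[\phi,\dot\phi]+\Delta,\qquad D_w[\phi,\dot\phi]\lesssim\mathcal N_a(f,g)+\Delta .$$

*In particular, for a slow solution,*

$$\mathbf d(t;w,a)^2\lesssim D_w+a^{-\kappa},\qquad D_w\lesssim\mathbf d(t;w,a)^2+a^{-\kappa}.\tag{2.5}$$

*Proof.* Expand $E-wP$ around $(\Phi,\Pi)$. The constant term is $M/\gamma_w+O(\Delta)$. The terms of order two and higher add up to $\mathcal E_b$ with $b\equiv w$. The linear term is the integral of

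$$(\Pi+w\Phi_x)(g+wf_x)+\big(\gamma_w^{-1}\Phi_x-W(\Phi)\big)\big(\gamma_w^{-1}f_x-W'(\Phi)f\big)+\gamma_w^{-1}\big(W(\Phi)f\big)_x .$$

By (2.3) and $f(0)=-\Phi(0)$, it is $O\big((\Delta\mathcal N_a)^{1/2}+\Delta\big)$. Now apply Lemma 2.3. For the background $\vec H_{w,a}$ we have $\Delta\simeq a^{-\kappa}$, which gives (2.5). ∎

## 3. Approximate solutions

The approximate solutions depend on $\sigma=(\lambda,v)$. Here $v$ is the velocity of the kink, and $\lambda^2$ is essentially $2M$ times its acceleration. Set

$$\epsilon=|\lambda|^{1/n},\qquad\ell=\epsilon^{1-n},\qquad\mu=\ell^{-1-\kappa/2}.$$

Then $|\lambda|^2=\ell^{-\kappa-1}\le\mu$. Let $\lambda_*>0$ be the value at which $\ell^{-\kappa}=2\kappa M\nu^2/c_n$, and let $\mathcal D=(0,\lambda_*]\times[-2\nu,2\nu]$. For $|\lambda|\lesssim\lambda_*$ we have

$$|\lambda|^2\lesssim\nu^2/\ell,\qquad\ell\gtrsim\nu^{-2/\kappa}\ge\nu^{-2/3}.\tag{3.1}$$

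**Theorem 3.1.** *For $\sigma\in\mathcal D$ there are a state $(\Phi,\Pi)\in\mathfrak X$, a function $b(x)$ and a vector field*

$$\mathcal X=G(\sigma)\,\lambda\partial_\lambda+A(\sigma)\,\partial_v,\qquad A=\frac{\lambda^2}{2M\gamma_v^3},$$

*all of class $C^1$ in $\sigma$, with the following properties. We write $a(\sigma)=a[\Phi]$ and $\mathcal Y=(\partial_\lambda a)^{-1}\partial_\lambda$.*

**(a)** *We have $\Pi=-b\Phi_x$, $b(0)=0$, $|b|\lesssim\nu$, $0\le\Phi<1$ and $\Phi_x\ge W(\Phi)$. For $|w|\le2\nu$, $D_w[\Phi,\Pi]\lesssim|w-v|^2+\ell^{-\kappa}$.*

**(b)** *We have $a=(c_n+o(1))\ell$, $\ \lambda\partial_\lambda a=-(\frac{n-1}n+o(1))a$, and $\mathcal Xa=\int m'(\Phi)\Pi\,dx=v$.*

**(c)** *We have $|b_x|\le\big(\frac n{n-1}|v|+o(\nu)\big)/a$, $\ |\mathcal Xb|\lesssim\nu^2/a$ and $|\mathcal Yb|\lesssim\nu/a$. Where $\Phi\gtrsim1$, we also have $|b_x|\lesssim\nu^2/a$.*

**(d)** *The residuals $r_1=\mathcal X\Phi-\Pi$ and $r_2=\mathcal X\Pi-\Phi_{xx}+U'(\Phi)$ satisfy*

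$$\|r_1\|_{H^1}+\|r_2\|_{L^2}\le e^{-c/\nu}\mu .$$

**(e)** *We have $\mathcal Y\Phi=-\xi\Phi_x$, where*

$$\big\|\xi\big(U'(\Phi)-(1-b^2)\Phi_{xx}\big)\big\|_{L^2}+\|\xi_x\Phi_x\|_{L^2}+\|\Phi_x\,\mathcal Yb\|_{L^2}\lesssim\mu .$$

To motivate the construction, suppose that $\phi$ is increasing in $x$, with inverse $x=X(t,s)$. Put $p=1/X_s$ and $\beta=X_t$. Then $\phi_x=p$ and $\phi_t=-\beta p$, and (1.1) becomes

$$\partial_t(\beta p)+\partial_s\Sigma=0,\qquad\Sigma=\tfrac12(1-\beta^2)p^2-U(s).\tag{3.2}$$

We integrate this equation from $s=1$, solve for $p$, and iterate.

Let $\omega(s)=M^{-1}\int_s^1W$, so that $\omega\simeq(1-s)^2$. Fix a smooth $\chi:[0,1)\to[0,1]$ that equals $1$ for $1-s\ge e^{-1/\nu}$ and $0$ for $1-s\le e^{-2/\nu}$. For $0<\tau\le2\tau_0$, where $\tau_0=10^{-2}$, let

$$\mathcal D_\tau=\{(\lambda,v)\in\mathbb C^2:\ |\arg\lambda|<\tau,\ 0<|\lambda|<e^\tau\lambda_*,\ |v|<(2+\tau)\nu\}.$$

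Given a small function $Y(\sigma;s)$, holomorphic in $\sigma$, define

$$\hat p=\sqrt{W^2+\lambda^2\omega(1+Y)},\qquad p=\gamma_v\hat p,\qquad q=1/p,$$

$$a=\int_0^1mq\,ds,\qquad G=\frac{v-A\,\partial_va}{\lambda\partial_\lambda a}.$$

With this choice of $G$ we have $\mathcal Xa=v$. Next, put

$$h=\mathcal X\log q,\qquad\beta=\int_0^s\chi hq,\qquad\pi=\beta p-v\gamma_vW,\qquad J=\int_s^1\mathcal X\pi .$$

Finally, define $\mathcal FY$ by

$$W^2+\lambda^2\omega(1+\mathcal FY)=\frac{1-v^2}{1-\beta^2}\big(W^2+\lambda^2\omega+2J\big).\tag{3.3}$$

We use the weights

$$\bar p=(s+\epsilon)^n(1-s),\qquad\varpi=\Big(\frac\epsilon{s+\epsilon}\Big)^{2n},\qquad\theta=(s+\epsilon)(1-s).$$

Let $\partial$ stand for either $\lambda\partial_\lambda$ or $\nu\partial_v$. At a point $\sigma$ define

$$\|Y\|=\sup_s\big(|Y|+\theta|Y_s|\big),\qquad[Y]=\|Y\|+\|\partial Y\|+\nu\|\partial^2Y\|,$$

with the maximum taken over the choices of $\partial$.

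**Lemma 3.2.** *If $[Y]\le\tau_0$ at $\sigma\in\mathcal D_{2\tau_0}$, then $\|\mathcal FY\|\le C_0\nu$ at $\sigma$. The constant $C_0\ge1$ is independent of $\nu$.*

*Proof.* **Step 1** (The vector field). We have $|\hat p|\simeq|\hat p+W|\simeq\bar p$ and $|\lambda|^2\omega\simeq\varpi\bar p^2$. Therefore

$$|\hat p-W|\lesssim\varpi\bar p,\qquad|\partial\log\hat p|+\nu|\partial^2\log\hat p|\lesssim\varpi .$$

For $s\le\frac34$ we have $\int_s^{3/4}\bar p^{-1}\lesssim(s+\epsilon)^{1-n}\le\ell$. Hence $|\partial a|+\nu|\partial^2a|\lesssim\ell$. In the formula

$$-\lambda\partial_\lambda a=\int_0^1mq\,\frac{\lambda^2\omega\,(2+2Y+\lambda\partial_\lambda Y)}{2\hat p^2}\,ds,\tag{3.4}$$

the integrand has small argument and modulus comparable to $m\varpi/\bar p$. So $|\lambda\partial_\lambda a|\simeq\ell$.

By (3.1), the coefficients $G$ and $A/\nu$ of $\mathcal X$ are $O(\nu/\ell)$, and their $\partial$-derivatives are $O(1/\ell)$. Since $h=-\gamma_v^2vA-\mathcal X\log\hat p$,

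$$|h|\lesssim\nu|\lambda|^2+\nu\varpi/\ell,\qquad|\partial h|\lesssim\nu|\lambda|^2+\varpi/\ell.\tag{3.5}$$

**Step 2** (The velocity of the level sets). Integration by parts gives $v=\mathcal Xa=-\int_0^1m'\beta\,ds$. So $\beta(s)-v$ is an average of $\beta(s)-\beta(s')$ over $s'\in[\frac14,\frac34]$.

For $s\le\frac12$ we use that $\varpi$ is decreasing and that $|\lambda|^2(s+\epsilon)^{1-n}\lesssim\varpi$. For $s\ge\frac12$ we use $\int_{1/4}^1\chi/\bar p\lesssim1/\nu$, $\ \varpi\simeq|\lambda|^2$ and $1/(\nu\ell)\lesssim\ell$. Then (3.5) gives

$$\begin{aligned}|\beta-v|&\lesssim\nu\varpi,&|\partial(\beta-v)|&\lesssim\varpi&&(s\le\tfrac12),\\|\beta-v|&\lesssim\varpi,&|\partial(\beta-v)|&\lesssim\ell\varpi&&(s\ge\tfrac12).\end{aligned}\tag{3.6}$$

In particular $|\beta|\lesssim\nu$. Since $\theta/\bar p=(s+\epsilon)^{1-n}$, (3.5) also gives $\theta|\beta_s|\lesssim\nu\varpi$.

**Step 3** (Conclusion). Write $\pi=(\beta-v)p+v\gamma_v(\hat p-W)$. By (3.6),

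$$|\mathcal X\pi|\lesssim\nu\varpi\bar p/\ell\quad(s\le\tfrac12),\qquad|\mathcal X\pi|\lesssim\nu\varpi\bar p\quad(s\ge\tfrac12).$$

Since $\varpi\bar p=|\lambda|^2(s+\epsilon)^{-n}(1-s)$, it follows that

$$|J|+\theta|J_s|\lesssim\nu|\lambda|^2\omega.\tag{3.7}$$

The function $k=(\beta^2-v^2)/(1-\beta^2)$ satisfies $|k|+\theta|k_s|\lesssim\nu\varpi$. Equation (3.3) reads

$$\lambda^2\omega\,\mathcal FY=2J+k\,(W^2+\lambda^2\omega+2J).$$

The last bracket and its $\theta\partial_s$-derivative are $O(\bar p^2)$, and $\theta|\omega'|\lesssim\omega$. Dividing by $\lambda^2\omega$ proves the lemma. ∎

*Proof of Theorem 3.1.* **Step 1** (Iteration). Let $\mathcal D^j=\mathcal D_{2\tau_0-j\tau_0/N}$ for $0\le j\le N$, where $N\le1/\nu$ is an integer. We apply Cauchy's inequalities in the variables $(\log\lambda,v/\nu)$. The weights change by bounded factors on the polydiscs involved. So there is $C_1\ge1$ such that every holomorphic $Z$ satisfies

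$$\sup_{\mathcal D^j}\,[Z]\le2C_1N\sup_{\mathcal D^{j-1}}\|Z\|.$$

Take $N=\lfloor\tau_0/(16C_0C_1\nu)\rfloor$, and define $Y_0=0$ and $Y_{j+1}=\mathcal FY_j$. By induction and Lemma 3.2, on $\mathcal D^j$ we have $[Y_j]\le\tau_0/2$ and $\|Y_{j+1}\|\le C_0\nu$.

Let $d_j=\sup_{\mathcal D^j}\|Y_{j+1}-Y_j\|$, so that $d_0\le C_0\nu$. On $\mathcal D^j$, Lemma 3.2 applies to $Y_{j-1}+z(Y_j-Y_{j-1})$ whenever $|z|\le\tau_0/(4C_1Nd_{j-1})$. This radius exceeds $1$, and the image under $\mathcal F$ is holomorphic in $z$. The Schwarz lemma gives

$$d_j\le\frac{8C_0C_1\nu N}{\tau_0}\,d_{j-1}\le\frac12d_{j-1}.$$

Thus $Y=Y_N$ satisfies

$$\|Y\|\lesssim\nu,\qquad\|\mathcal FY-Y\|\le e^{-c/\nu}\qquad\text{on }\mathcal D_{\tau_0}.\tag{3.8}$$

The function $Y$ is real on $\mathcal D$. Cauchy's inequalities with a fixed radius, applied to (3.8) and to the bounds on $|\beta-v|$ in (3.6), give on $\mathcal D$

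$$\|\partial Y\|\lesssim\nu,\qquad|\partial(\beta-v)|\lesssim\min(\nu,\varpi).\tag{3.9}$$

**Step 2** (Proof of (a), (b), (c)). For $\sigma\in\mathcal D$, the map $X(s)=\int_0^sq$ is a bijection from $[0,1)$ to $[0,\infty)$. Define

$$\Phi=X^{-1},\qquad b=\beta(\Phi),\qquad\Pi=-b\Phi_x .$$

Then $\Phi_x=p(\Phi)$, $\ b_x=\chi h$, $\ dx=q\,ds$ and $a[\Phi]=\int_0^1mq\,ds$.

Part (a) follows from $|\beta-v|p+|\hat p-W|\lesssim\varpi\bar p$ and $\int_0^1\varpi^2\bar p\,ds\lesssim\ell^{-\kappa}$.

For (b), substitute $s=\epsilon s'$ in the formula for $a$ and in (3.4), and use dominated convergence together with

$$\int_0^\infty(1+s^{2n})^{-3/2}ds=\tfrac{n-1}nc_n .$$

The identities for $v$ were obtained in the proof of Lemma 3.2.

By (3.9) we have $\partial_va=O(\ell)$. Hence $|G|\le(\frac n{n-1}|v|+o(\nu))/a$. Also, by (3.9),

$$h=-G\,\frac{\lambda^2\omega(1+Y)}{\hat p^2}+O(\nu^2/\ell).$$

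The fraction lies in $[0,1]$, and it is $O(\lambda^2)$ for $s\gtrsim1$. This gives both bounds on $b_x$.

For any vector field $\mathcal Z$ on $\mathcal D$ we have $\mathcal Z\Phi=-(\mathcal ZX)p$ and $\mathcal Zb=\mathcal Z\beta-(\mathcal ZX)b_x$. Put $\xi=\mathcal YX$. Then

$$|\xi_x|=|\mathcal Y\log q|\lesssim\varpi/\ell,\qquad|\xi|\lesssim1+|\log(1-s)|.\tag{3.10}$$

On the support of $\chi$ we have $|\xi|\lesssim1$ and $|\mathcal XX|\lesssim\nu$. Together with (3.9), this proves the rest of (c).

**Step 3** (Proof of (d), (e)). Let $\Upsilon=\lambda^2(1-s)/(s+\epsilon)$. Direct integration gives

$$\big\|(1+|\log(1-s)|)\Upsilon\big\|_{L^2(dx)}^2\lesssim\lambda^4\epsilon^{-n-1}=\mu^2.\tag{3.11}$$

By (3.3), the function $\Sigma$ of (3.2) equals

$$\Sigma=\tfrac12\lambda^2\omega+J+\Sigma_1,\qquad\Sigma_1=\tfrac12(1-\beta^2)\gamma_v^2\lambda^2\omega\,(Y-\mathcal FY).$$

By (3.8), $|\partial_s\Sigma_1|\lesssim e^{-c/\nu}\Upsilon$. Since $\mathcal X(v\gamma_v)=\lambda^2/2M$, we have

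$$\mathcal X(\beta p)=-\partial_s\big(\tfrac12\lambda^2\omega+J\big).$$

Write $\mathcal XX=\beta+\beta^\sharp$, where $\beta^\sharp=\int_0^s(1-\chi)hq$. The chain rule gives

$$r_1=-\beta^\sharp p,\qquad r_2=-\partial_s\Sigma_1+\beta^\sharp p\,\partial_s(\beta p).$$

The function $\beta^\sharp$ is supported in $1-s\le e^{-1/\nu}$. There we have

$$|\beta^\sharp|\lesssim\lambda^2|\log(1-s)|,\qquad|\partial_x\beta^\sharp|\lesssim\lambda^2,\qquad p\simeq1-s,\qquad|p_s|+|(\beta p)_s|\lesssim1.$$

With (3.11), this proves (d).

For (e), note that

$$U'(\Phi)-(1-b^2)\Phi_{xx}=-\Sigma_s-b\,b_x\,p .$$

By (3.5), (3.7), (3.9) and (3.10), each of $\Sigma_s$, $b_xp$, $\xi_xp$ and $p\,\mathcal Yb$ is $O(\Upsilon)$. We conclude with (3.10) and (3.11). ∎

## 4. Energy estimate

Fix the exponents

$$\frac n{n-1}<\kappa_0:=\frac{2n+1}{2(n-1)}<\kappa_1:=\frac{4n+3}{4(n-1)}<\kappa .$$

**Theorem 4.1.** *Let $\phi$ be a solution such that, at some time $t_0$,*

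$$a(t_0)\ge e^{1/\nu},\qquad D_{-\nu}(t_0)\le a(t_0)^{-\kappa_1}.\tag{4.1}$$

*Then there are times $t_1>t_->t_0$ and an increasing function $v:[t_0,t_1]\to[-\nu,2\nu]$ with the following properties.*

1. *We have $v(t_1)\ge\nu/2$ and $a(t_1)\ge e^{c/\nu}$, and $\min_{[t_0,t_1]}a$ is given by (1.5).*
2. *On $[t_0,t_1]$, $\ D_{v(t)}(t)\lesssim a(t)^{-\kappa}+e^{-c/\nu}$.*
3. *On $[t_0,t_-]$, $\ -2\nu\le\dot a\le-\nu/3$ and $D_{-\nu}(t)\lesssim a(t)^{-\kappa_1}$. Moreover, $a(t_-)\simeq\nu^{-2/\kappa}$.*

### 4.1. Dynamics of the modulation parameters

By Lemma 2.1 the solution is slow. By Theorem 3.1(b), $a(\lambda,v)$ is strictly decreasing in $\lambda$. We may therefore define $\sigma(t)=(\lambda(t),v(t))$ by

$$a(\sigma(t))=a[\phi(t)],\qquad\dot v=A(\sigma),\qquad v(t_0)=-\nu .$$

Only the position is modulated. With $\zeta=\dot a-v$, we have $\dot\sigma=\mathcal X+\zeta\mathcal Y$.

By Theorem 3.1(a) and Lemma 2.2, the pair $(\Phi,\Pi)$ with parameter $\sigma(t)$ is a background. Define $f,g,R$ as in Section 2, and let $\mathcal E=\mathcal E_b$ with the function $b$ of Theorem 3.1. Lemmas 2.3 and 2.4 give

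$$\mathcal E(t_0)\lesssim a(t_0)^{-\kappa_1}.\tag{4.2}$$

We work on the maximal interval starting at $t_0$ on which

$$\lambda<\lambda_*,\qquad|v|<2\nu,\qquad\mathcal E<\nu^6.\tag{4.3}$$

There

$$|\zeta|=\Big|\int\big(m'(\phi)\phi_t-m'(\Phi)\Pi\big)dx\Big|\lesssim\mathcal E^{1/2}\le\nu^3.\tag{4.4}$$

Let $V(a)=c_n^{\kappa+1}a^{-\kappa}/(2\kappa M)$. By Theorem 3.1(b), $\dot v=-(1+o(1))V'(a)>0$. Hence

$$\frac d{dt}\Big(\frac{v^2}2+V(a)\Big)=o(\nu)\,\dot v,$$

and therefore

$$\tfrac12v^2+V(a)=\big(\tfrac12+o(1)\big)\nu^2.\tag{4.5}$$

This strictly improves the first two inequalities in (4.3). The motion has three successive phases.

* **Approach** ($v\le-\nu/2$). Here $-2\nu\le\dot a\le-\nu/3$.
* **Turn** ($|v|\le\nu/2$). Here $a\simeq\nu^{-2/\kappa}$ and $\dot v\simeq\nu^2/a$. So this phase lasts a time $O(a/\nu)$.
* **Departure** ($v\ge\nu/2$). Here $\dot a\ge\nu/3$.

In particular,

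$$\int\mu\,dt\lesssim\nu^{-1}(\nu^{-2/\kappa})^{-\kappa/2}=1.\tag{4.6}$$

### 4.2. The energy functional

**Lemma 4.2.** *While (4.3) holds,*

$$\dot{\mathcal E}\le\Big(\frac n{n-1}\frac{|\dot a|}a+o(1)\frac\nu a+C\mu\Big)\mathcal E+e^{-c/\nu}\mu\,\mathcal E^{1/2}.\tag{4.7}$$

*Proof.* The remainder satisfies

$$f_t=g-r_1-\zeta\mathcal Y\Phi,\qquad g_t=f_{xx}-\partial_fR-r_2-\zeta\mathcal Y\Pi .$$

Also $\Phi_t=\Pi+r_1+\zeta\mathcal Y\Phi$ and $\partial_fR-\partial_\Phi R=U''(\Phi)f$. We differentiate $\mathcal E$ and integrate by parts. There are no boundary terms, because $f$, $g$ and $b$ vanish at $x=0$. The result is

$$\begin{aligned}\dot{\mathcal E}={}&-\int b_x\big(\tfrac12g^2+\tfrac12f_x^2-R\big)+\int(\Pi+b\Phi_x)\,\partial_\Phi R+\int b_t\,gf_x\\&-\Lambda(r_1,r_2)-\zeta\Lambda(\mathcal Y\Phi,\mathcal Y\Pi),\end{aligned}$$

where

$$\Lambda(u_1,u_2)=\int\Big(\partial_xu_1\,(f_x+bg)+U''(\Phi)u_1f+u_2\,(g+bf_x)\Big)dx .$$

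The second integral vanishes, since $\Pi=-b\Phi_x$. This is the reason for our choice of $b$.

We split the first integral at $x=a-K$. By (2.4) and Theorem 3.1(c), it is at most $\big(\frac n{n-1}|v|+o(\nu)\big)\mathcal E/a$. Next, $b_t=\mathcal Xb+\zeta\mathcal Yb=O(\nu^2/a)$. By (2.3) and Theorem 3.1(d),

$$|\Lambda(r_1,r_2)|\lesssim e^{-c/\nu}\mu\,\mathcal E^{1/2}.$$

For the last term, insert $\mathcal Y\Phi=-\xi\Phi_x$ and $\mathcal Y\Pi=-b\,\partial_x\mathcal Y\Phi-\Phi_x\mathcal Yb$. We also use

$$-\int\xi f\,\partial_x\big(U'(\Phi)\big)=\int U'(\Phi)\,(\xi f)_x .$$

This gives

$$\begin{aligned}\Lambda(\mathcal Y\Phi,\mathcal Y\Pi)={}&\int\xi\big(U'(\Phi)-(1-b^2)\Phi_{xx}\big)f_x+\int\xi_x\big(U'(\Phi)f-(1-b^2)\Phi_xf_x\big)\\&-\int\Phi_x\,(\mathcal Yb)\,(g+bf_x).\end{aligned}$$

By (2.3) and Theorem 3.1(e), this is $O(\mu\mathcal E^{1/2})$. Together with (4.4), this proves (4.7). ∎

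*Proof of Theorem 4.1.* **Step 1** (Approach). In this phase $\nu\le3|\dot a|$. So the coefficient of $\mathcal E$ in (4.7) is at most $\kappa_0|\dot a|/a+C\mu$. The quantity $y=(a^{\kappa_0}\mathcal E)^{1/2}$ therefore satisfies

$$\dot y\lesssim\mu y+e^{-c/\nu}a^{-1-(\kappa-\kappa_0)/2}.$$

The last term is integrable because $\kappa>\kappa_0$. By (4.2) and (4.6),

$$a^{\kappa_0}\mathcal E\lesssim a(t_0)^{\kappa_0-\kappa_1}+e^{-c/\nu}\nu^{-2}a^{\kappa_0-\kappa}.$$

Consequently $\mathcal E\le e^{-c/\nu}$. Since $a\le a(t_0)$, we also get $\mathcal E\lesssim a^{-\kappa_1}$.

The approach thus ends at a finite time $t_-$, with (4.3) still valid. During this phase,

$$0\le v+\nu=\int_{t_0}^tA\lesssim\nu^{-1}a^{-\kappa}\lesssim a^{-\kappa/2}.$$

Lemma 2.4 and Theorem 3.1(a) now give assertion 3.

**Step 2** (Turn and departure). The coefficient of $\mathcal E$ in (4.7) has a bounded integral over the turn. So $\mathcal E\le e^{-c/\nu}$ persists through the turn.

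During the departure, we apply the argument of Step 1 to $(a^{-\kappa_0}\mathcal E)^{1/2}$. It gives $\mathcal E\le e^{-c_0/\nu}a^{\kappa_0}$ for some $c_0>0$. Hence (4.3) holds until the time $t_1$ at which $a=\exp\big(c_0/(2\kappa_0\nu)\big)$, and $\mathcal E\le e^{-c/\nu}$ on $[t_0,t_1]$.

Assertion 2 follows from Lemma 2.4 and Theorem 3.1(a). Since $v$ passes through zero, (4.5) gives (1.5). ∎

## 5. Orbital stability of two receding kinks

The following is the relativistic form of the monotonicity argument of [10, 11]. It does not use the behaviour of $U''$ at $0$.

**Theorem 5.1.** *For every solution in $\mathfrak X$, the momentum $P$ is nondecreasing. If $D_\nu(t_1)\le\delta\le\nu^4$, then for all $t\ge t_1$,*

$$D_\nu(t)\le\delta,\qquad|\dot a-\nu|\lesssim\delta^{1/2},\qquad\mathbf d(t;\nu,a(t))^2\lesssim\delta+a(t_1)^{-\kappa}.$$

*The same holds for $t\le t_1$ with $-\nu$ in place of $\nu$.*

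*Proof.* Since $\phi(t,0)=0$, we have

$$\dot P=T_{11}(t,0)=\tfrac12\phi_x(t,0)^2\ge0 .$$

By (2.1), $D_\nu$ is nonincreasing. The solution is slow by Lemma 2.1. Then (2.2) bounds $\dot a-\nu$, so $a$ increases, and (2.5) bounds the distance. The last statement follows by time reversal. ∎

## 6. Proof of Theorem 1.1

Let $\phi$ satisfy (1.2). By Step 1 of the proof of Theorem 1.2, $E=M\gamma_\nu$ and $P\to-M\nu\gamma_\nu$ as $t\to-\infty$. By Theorem 1.2 and (2.5), condition (4.1) holds for all sufficiently negative $t_0$. We apply Theorem 4.1.

At the time $t_1$ we have $D_{v(t_1)}(t_1)\le e^{-c/\nu}$. Lemma 2.1 gives

$$M\,|\gamma_\nu-\gamma_{v(t_1)}|+|P(t_1)-Mv(t_1)\gamma_{v(t_1)}|\le e^{-c/\nu}.$$

Since $v(t_1)\ge\nu/2$, it follows that $|v(t_1)-\nu|\le e^{-c/\nu}$. Hence

$$D_\nu(t_1)=\nu\big(M\nu\gamma_\nu-P(t_1)\big)\le e^{-c/\nu}.$$

Theorem 5.1 now gives (1.3).

The inequalities $D_{\pm\nu}\ge0$ give $|P|\le M\nu\gamma_\nu$. Together with the bound on $D_\nu(t_1)$ and the monotonicity of $P$, this proves the claims about $w(t)$.

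The value $w(t)$ minimizes (2.1) over $w$. We compare it with $-\nu$ for $t\le t_0$, with $v(t)$ on $[t_0,t_1]$, and with $\nu$ for $t\ge t_1$. Theorems 4.1 and 5.1 give

$$D_{w(t)}(t)\lesssim a(t)^{-\kappa}+e^{-c/\nu}\qquad\text{for all }t .$$

Then (2.2) and (2.5) give (1.4).

Finally, by Theorem 5.1, $a$ decreases before $t_0$ and increases after $t_1$. So (1.5) follows from Theorem 4.1. ∎

## Appendix A. Proof of Theorem 1.2

We first relate the decay of $D_\nu$ to the position of the kink. The statement is given for $t\to+\infty$, and we apply it to $\phi(-t)$. The constant $C_\phi$ may depend on the solution, on $\nu$ and on the exponents, while $C$ does not.

**Lemma A.1.** *Let $\phi$ be a solution with $D(t):=D_\nu(t)\to0$ as $t\to+\infty$.*

1. *If $D=O(t^{-\kappa'})$ for some $\kappa'>1$, then $a(t)-\nu t$ converges.*
2. *If $a(t)-\nu t$ is bounded, then $D=O(t^{-\kappa'})$ for every $\kappa'<\kappa$.*

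*Proof.* **Step 1** (Centre of energy). Lemma 2.1 gives $E=M\gamma_\nu$, and hence $D=\nu(\nu E-P)$. By (2.2), $a/t\to\nu$. By (2.5),

$$T_{00}\le C(1+|x-a|)^{-\kappa-1}+\mathsf n(t,x),\qquad\mathsf n\ge0,\qquad\int\mathsf n\,dx\le CD+C_\phi t^{-\kappa}.\tag{A.1}$$

Let $Z(t)=\int\big(\min(x,2\nu t)-\nu t\big)T_{00}\,dx$. The conservation law for $T_{00}$ and (A.1) give

$$\dot Z=P-\nu E+O\Big(\int_{2\nu t}^\infty T_{00}\Big),\qquad\text{so}\qquad\Big|\dot Z+\frac D\nu\Big|\le CD+C_\phi t^{-\kappa}.\tag{A.2}$$

Moreover, $Z=(a-\nu t)E+Z_1$, where $Z_1=\int\big(\min(x,2\nu t)-a\big)T_{00}\,dx$. Since $\kappa>1$, (A.1) gives

$$|Z_1|\le C_\phi+C\nu\,tD(t).$$

Suppose that $tD\to0$. Then $Z_1$ converges. Indeed, $T_{00}(t,\cdot+a)$ converges in $L^1_{\rm loc}$ by (2.5), and (A.1) makes the tails uniformly small. Under the hypothesis of assertion 1, $\dot Z$ is integrable by (A.2). This proves assertion 1.

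Now suppose that $a-\nu t$ is bounded. Integrating (A.2) from a large time $T$ gives

$$\frac1\nu\int_T^tD\le C_\phi+C\nu\,tD(t)+C\int_T^tD .$$

Since $D$ is nonincreasing, $tD(t)\le2\int_T^tD$ for $t\ge2T$. For small $\nu$ the last two terms can be absorbed on the left. So $D$ is integrable, and $tD\to0$.

**Step 2** (Virial identity). Fix a small $\eta>0$ such that $\kappa'=(1-2\eta)\kappa>1$. For $\alpha\in[1,2]$, let $\psi_\alpha=\nu t-\alpha t^{1-\eta}$ and

$$Q_\alpha=\frac{\psi_\alpha}\nu D+\int_0^{\psi_\alpha}(\psi_\alpha-x)\,T_{01}\,dx .$$

By (A.1),

$$I:=\int_0^{\psi_1}T_{00}\,dx\le CD+C_\phi t^{-\kappa'}.$$

Since $|T_{01}|\le T_{00}$, we get $|Q_\alpha-tD|\le\frac12tD+C_\phi t^{1-\kappa'}$ for large $t$. In particular $Q_\alpha\to0$.

When we differentiate $Q_\alpha$, the two fluxes at $x=0$ cancel, because $\dot D=-\nu T_{11}(t,0)$. Therefore

$$\dot Q_\alpha=\frac{\dot\psi_\alpha}\nu D+\int_0^{\psi_\alpha}\big(\dot\psi_\alpha T_{01}-T_{11}\big)dx .$$

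Restricting the sum of squares that defines $D$ to $[0,\psi_\alpha]$ gives

$$D\ge\int_0^{\psi_\alpha}(T_{00}-\nu T_{01})\,dx-C|\phi(t,\psi_\alpha)|^{n+1}.$$

Since $T_{11}\le T_{00}$, we deduce

$$\dot Q_\alpha\ge-C_\phi t^{-\eta}I-C|\phi(t,\psi_\alpha)|^{n+1}.$$

On $[0,\psi_1]$ we have $\phi^{2n}\lesssim T_{00}$. Hölder's and Young's inequalities then give

$$\int_1^2|\phi(t,\psi_\alpha)|^{n+1}d\alpha\lesssim\big(t^{\eta-1}I\big)^{\frac{n+1}{2n}}\le t^{-\eta}I+t^{-\kappa'}.$$

Averaging over $\alpha$ and integrating from $t$ to $\infty$, we obtain

$$tD(t)\le C_\phi\int_t^\infty s^{-\eta}D(s)\,ds+C_\phi t^{1-\kappa'}.$$

The finite quantity $S(t)=\sup_{s\ge t}sD(s)$ therefore satisfies

$$S(t)\le C_\phi t^{-\eta}S(t)+C_\phi t^{1-\kappa'}.$$

For large $t$ this gives $D\le C_\phi t^{-\kappa'}$. Since $\eta$ can be taken arbitrarily small, assertion 2 follows. ∎

*Proof of Theorem 1.2.* **Step 1** (Rate of convergence). Assume (1.2). Let $f$ be the difference between $\phi$ and the kink, and let $\rho$ be the weight centred at $-\nu t$. The inequality

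$$\|f\|_{L^\infty}^{n+1}\lesssim\|f^n\|_{L^2}\|f_x\|_{L^2}$$

shows that $f\to0$ uniformly. Hence $a(t)+\nu t\to0$.

The Taylor remainder of $U$ is $O(\rho^2f^2+f^{2n})$. With (2.3), this shows that $E$ and $P$ converge to the energy $M\gamma_\nu$ and the momentum $-M\nu\gamma_\nu$ of the kink. Thus $D_{-\nu}\to0$. Lemma A.1(2) and (2.5) give the stated rate.

**Step 2** (Existence). Let $\lambda_j\to0$, and let $\phi_j$ be the solution whose initial datum is $(\Phi,\Pi)$ with parameter $(\lambda_j,-\nu)$. By Theorem 3.1(a) and (b), condition (4.1) holds for large $j$.

Translate time so that the time $t_-$ of Theorem 4.1 becomes $0$. The initial times $t_{0,j}$ then tend to $-\infty$. On $[t_{0,j},0]$ we have

$$a[\phi_j(t)]\simeq\nu^{-2/\kappa}+\nu|t|,\qquad D_{-\nu}[\phi_j,\partial_t\phi_j]\le C_\nu(1+|t|)^{-\kappa_1}.$$

By (2.5), the pairs $(\phi_j-1,\partial_t\phi_j)$ are bounded in $H^1\times L^2$, locally uniformly in $t\le0$. Along a subsequence, $\phi_j$ converges locally uniformly, and its first derivatives converge weakly in $L^2$ at each time.

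The limit $\phi$ is a bounded weak solution of (1.1) with values in $\mathfrak X$. By d'Alembert's formula and Gronwall's lemma, it is the usual solution with its data at $t=0$. Weak lower semicontinuity gives

$$D_{-\nu}(t)\le C_\nu(1+|t|)^{-\kappa_1}\qquad\text{for }t\le0 .$$

Since $\kappa_1>1$, Lemma A.1(1) shows that $a(t)+\nu t$ has a limit as $t\to-\infty$. A time translation makes this limit zero, and then (2.5) gives (1.2). ∎
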